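\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathfrak N}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathscr D}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\FF}{\dot F^{s,L}_{p,q}(dw)}
\newcommand{\BB}{\dot B^{s,L}_{p,q}(dw)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\f}{\frac}
\newcommand{\vc}{\infty}
\newcommand{\lesi}{\lesssim}

\begin{document}

\title[Sharp multiplier theorems in Dunkl settings]{Sharp multiplier theorems and translations in Dunkl settings}
\author{Claude}
\date{Autonomous unpublished manuscript}

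\begin{abstract}
We determine exactly how much $L^r$-Sobolev smoothness, $2\le r\le\vc$, is needed in the H\"ormander multiplier theorem for the Dunkl transform on the Besov and Triebel--Lizorkin spaces associated with the Dunkl Laplacian. The root system and the indices $s\in\mathbb R$, $0<p,q<\vc$ are arbitrary. For an irreducible system of rank $N$ and homogeneous dimension $\N$, the Triebel--Lizorkin estimate with smoothness $\alpha>0$ holds if and only if
\[
\alpha>\max\{N/r,\ \N|1/p-1/2|,\ N|1/q-1/2|\}.
\]
The result is new even for $L^p$. We also prove that the Dunkl translation $\tau_x$ is bounded on every $L^p$, $1\le p\le\vc$, when $x$ lies on no reflecting hyperplane. The translations are uniformly bounded for $p$ near $2$, and uniformly bounded on $L^1$ for the non-crystallographic irreducible systems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dunkl analysis is a deformation of Fourier analysis attached to a finite reflection group. We begin with the framework, for which we refer to \cite{J1,R1,DH1,B}.

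Let $R\subset\RN$ be a reduced root system with $\|\nu\|^2=2$ for $\nu\in R$. Let $G$ be the group generated by the reflections $\sigma_\nu$, and let $k:R\to[0,\vc)$ be $G$-invariant. For $\Sigma\subset R$ put $k(\Sigma)=\sum_{\nu\in\Sigma}k(\nu)$. The weight, the homogeneous dimension and the Dunkl operators are
\[
w(x)=\prod_{\nu\in R}|\ip x\nu|^{k(\nu)},\qquad \N=N+k(R),
\]
\[
D_\eta f(x)=\partial_\eta f(x)+\sum_{\nu\in R}\f{k(\nu)}2\ip\nu\eta\f{f(x)-f(\sigma_\nu x)}{\ip\nu x}.
\]
We write $dw=w(x)dx$ and $\|\cdot\|_p=\|\cdot\|_{L^p(dw)}$. The Dunkl kernel $E(\cdot,y)$ solves $D_\eta f=\ip\eta yf$, $f(0)=1$. It is entire and symmetric, and it satisfies $E(\sigma x,\sigma y)=E(x,y)$ for $\sigma\in G$ and $E(\lambda x,y)=E(x,\lambda y)$ for $\lambda\in\mathbb C$. The Dunkl transform
\[
\F f(\xi)=c_k^{-1}\int_{\RN}E(-i\xi,x)f(x)\,dw(x),\qquad c_k=\int_{\RN} e^{-\|x\|^2/2}dw(x),
\]
is unitary on $L^2(dw)$ and preserves the Schwartz class. The multiplier operator with symbol $m$ is $T_mf=\F^{-1}(m\F f)$. The symbol $\|\xi\|^2$ gives the Dunkl Laplacian $L$, and the symbol $E(ix,\xi)$ gives the Dunkl translation $\tau_x$.

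Fix $0\le\varphi\in C_c^\vc(1/2,2)$ with $\varphi=1$ on $[3/4,5/4]$ and $\sum_{j\in\Z}\varphi(2^{-j}\lambda)=1$ for $\lambda>0$. For $s\in\mathbb R$, $0<p,q<\vc$ and $f\in L^2(dw)$, set $f_j=2^{js}\varphi(2^{-j}\sqrt L)f$ and
\begin{equation}\label{eq-norms}
\|f\|_{\FF}=\Big\|\Big(\sum_j|f_j|^q\Big)^{1/q}\Big\|_p,\qquad
\|f\|_{\BB}=\Big(\sum_j\|f_j\|_p^q\Big)^{1/q}.
\end{equation}
These norms define the Triebel--Lizorkin and Besov spaces associated with $L$. Other partitions of unity give equivalent norms, and the $L^2$ functions of finite norm are dense. The space $\dot F^{0,L}_{p,2}(dw)$ is $L^p(dw)$ for $p>1$ and the Hardy space $H^p_L(dw)$ for $p\le1$. See \cite{BBD} and \cite[Section 3.2]{B}.

Let $\psi$ be a smooth radial function which is supported in $\{1/4\le\|\xi\|\le4\}$ and equals $1$ on $\{1/2\le\|\xi\|\le2\}$. With $\|h\|_{W^r_\alpha}=\|(I-\Delta)^{\alpha/2}h\|_{L^r(d\xi)}$, put
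\[
\|m\|_{r,\alpha}=\sup_{t>0}\|\psi(\cdot)m(t\cdot)\|_{W^r_\alpha}.
\]
Dziuba\'nski and Hejna \cite{DH1} proved that $T_m$ is bounded on $L^p(dw)$, $1<p<\vc$, if $\|m\|_{2,\alpha}<\vc$ for some $\alpha>\N$. They also showed that $\alpha>\N/2$ is enough under the hypothesis
\begin{equation}\label{eq-L1}
\sup_{x\in\RN}\|\tau_x\|_{L^1(dw)\to L^1(dw)}<\vc .
\end{equation}
Our starting point is the following theorem of Bui.

\begin{thm}[{\cite[Theorems 1.3 and 4.1]{B}}]\label{thm-Bui}
Let $s\in\mathbb R$, $0<p,q<\vc$ and $\alpha>\N\big(\f1{1\wedge p\wedge q}-\f12\big)$. If $\|m\|_{\vc,\alpha}<\vc$, then $T_m$ is bounded on $\FF$ and on $\BB$. If \eqref{eq-L1} holds, then $\|m\|_{2,\alpha}<\vc$ suffices.
\end{thm}

Hypothesis \eqref{eq-L1} has since been removed in two cases. Chang, Li, Wen and Wu \cite{CLWW} obtained $L^p$ bounds and weak type $(1,1)$ from $\|m\|_{2,\alpha}<\vc$, $\alpha>\N/2$. Building on this, Dziuba\'nski and Hejna-{\L}y\.zwa \cite{DH3} treated $H^p_L(dw)$, $p\le1$, for $\alpha>\N(1/p-1/2)$.

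\medskip

Our first aim is to find the exact threshold for all indices. It depends on the irreducible components of $R$. Roots with $k(\nu)=0$ affect none of the objects above, so we discard them and \emph{assume $k>0$ throughout}; the set $R$ may then be empty. Write $\RN=V_0\oplus V_1\oplus\cdots$, where $V_0=R^\perp$ and $V_1,V_2,\dots$ are spanned by the irreducible components $R_1,R_2,\dots$ of $R$. With $R_0=\emptyset$, put $N_i=\dim V_i$, $\N_i=N_i+k(R_i)$ and
\[
\theta(p)=\Big|\f1p-\f12\Big|,\qquad
\alpha(p,r)=\sum_{i\ge0}\max\Big\{\f{N_i}r,\ \N_i\,\theta(p)\Big\}.
\]

\begin{thm}\label{mainthm}
Let $s\in\mathbb R$, $0<p,q<\vc$, $2\le r\le\vc$ and $\alpha>0$.
\begin{enumerate}[\rm(a)]
\item The estimate $\|T_mf\|_{\FF}\le C\|m\|_{r,\alpha}\|f\|_{\FF}$ holds for all bounded $m$ and all $f\in L^2(dw)$ if and only if
\[
\alpha>\max\{\alpha(p,r),\ N\theta(q)\}.
\]
\item The corresponding estimate on $\BB$ holds if and only if $\alpha>\alpha(p,r)$.
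\end{enumerate}
\end{thm}

Theorem \ref{mainthm} contains Theorem \ref{thm-Bui} without the hypothesis \eqref{eq-L1}. It also contains the $L^p$ estimates of \cite{CLWW} and the $H^p$ estimates of \cite{DH3}. We point out three consequences.

First, suppose that $R$ is irreducible and spans $\RN$, and that $1<p<\vc$. The sharp condition on $L^p(dw)$ for $r=2$ is then
\[
\alpha>\max\{N/2,\ \N|1/p-1/2|\}.
\]
This threshold is always smaller than $\N/2$, and for $p$ near $2$ it does not depend on $k$. For $p\neq2$ it is also smaller than the value $N/2+(\N-N)\theta(p)$ obtained by interpolating \cite{CLWW} with Plancherel's theorem.

Second, the index $q$ enters only through the dimension $N$, and not through $\N$.

Third, the theorem applies to the Besov and Triebel--Lizorkin spaces of \cite{HMY} on $(\RN,\|\cdot\|,dw)$. By \cite[Theorem 1.1]{B}, these coincide with the spaces above when $|s|<1$ and $p$, as well as $q$ in the Triebel--Lizorkin case, exceeds $\max\{\f{\N}{\N+1},\f{\N}{\N+1+s}\}$.

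For $k=0$ the sufficiency goes back to Calder\'on and Torchinsky \cite{CT} on $L^p$ and is due to Park \cite{P} on Triebel--Lizorkin spaces. Necessary conditions involving $q$ appear in \cite{CS,P}, and the failure of the limiting case on $L^p$ in \cite{Sl}. Related one-dimensional results for Hankel multipliers are in \cite{GT}.

\medskip

Our second aim concerns \eqref{eq-L1} itself. This condition holds in rank one \cite{R0}, and hence for products of rank one systems. For general $R$, the boundedness of $\tau_x$ on $L^p(dw)$ for any $p\ne2$ is a well-known open problem; see \cite{DH1,DH2}. We prove the following.

\begin{thm}\label{thm-translation}
\begin{enumerate}[\rm(a)]
\item If $x$ lies on no reflecting hyperplane, then $\tau_x$ is bounded on $L^p(dw)$ for all $1\le p\le\vc$.
\item There is $\theta_0>0$ such that $\sup_x\|\tau_x\|_{L^p(dw)\to L^p(dw)}<\vc$ whenever $\theta(p)<\theta_0$. For $R=A_2$ this holds for all $1<p<\vc$.
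\item Condition \eqref{eq-L1} holds if every irreducible component of $R$ is of type $A_1$, $H_3$, $H_4$ or $I_2(h)$ with $h\ge5$.
\end{enumerate}
\end{thm}

We do not settle \eqref{eq-L1} for all root systems. What remains open is uniformity as $x$ approaches the reflecting hyperplanes, for the remaining crystallographic systems. Theorem \ref{mainthm} does not depend on this question. Our method also shows that the representing measures of the intertwining operator are absolutely continuous at regular points for all $k>0$ (Corollary \ref{cor-ac}). This was conjectured in \cite{RJ} and proved for $k>1/2$ by Langen \cite{La}.

Both theorems rest on bounds for $E(ix,\xi)$. For Theorem \ref{mainthm} we need only $w(x)w(\xi)|E(ix,\xi)|^2\lesi1$, which is due to Chang, Li, Wen and Wu \cite[Proposition 1.2]{CLWW}; the case of a fixed regular $\xi$ is in \cite{La}. That bound gives no decay when $x$ or $\xi$ lies on a reflecting hyperplane. For Theorem \ref{thm-translation} we prove a refinement which does, namely Theorem \ref{thm-kernel}.

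\medskip

Section 2 introduces dyadic cubes adapted to $G$ and proves the kernel estimate. Theorem \ref{mainthm} is proved in Section 3 and Theorem \ref{thm-translation} in Section 4. We write $A\lesi B$ if $A\le CB$ with $C$ independent of the main parameters, and $A\simeq B$ if $A\lesi B\lesi A$. Also, $a\wedge b=\min\{a,b\}$.

\section{Preliminaries}

\subsection{Dyadic cubes adapted to the reflection group}
Fix simple roots $\nu_1,\dots,\nu_n$, with positive roots $R_+$ and open chamber $\C$. Let $\nu_{n+1},\dots,\nu_N$ be an orthonormal basis of $V_0$. For $x\in\RN$, let $x^+$ be the point of the orbit of $x$ in $\overline\C$, and put
\[
x_i=\ip{\nu_i}{x^+},\qquad \delta(x)=\min_{i\le n}x_i,
\]
with $\delta=\vc$ if $n=0$. The orbit distance $d(x,y)=\min_{\sigma\in G}\|x-\sigma y\|$ equals $\|x^+-y^+\|$. We shall often use
\begin{equation}\label{eq-volume}
w(B(x,t))\simeq t^N\prod_{\nu\in R}(|\ip x\nu|+t)^{k(\nu)} .
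\end{equation}

Let $\D_j$ be the family of nonempty sets
\[
Q=\{x:\ a_i\le 2^jx_i<a_i+1,\ 1\le i\le N\},\qquad a\in\Z^N.
\]
These \emph{cubes} are $G$-invariant and form nested partitions of $\RN$. For $x\in Q\in\D_j$ we have $|Q|\simeq2^{-jN}$ and $w(Q)\simeq w(B(x,2^{-j}))$. Let $Q^*$ be the union of the cubes of $\D_j$ whose $d$-distance from $Q$ is at most $2^{1-j}$. The sets $Q^*$, $Q\in\D_j$, have bounded overlap. We call $Q\in\D_j$ \emph{remote} if $\delta\ge2^{-j}$ on $Q^*$. For a function $g$ put
\[
[g]_j=\sum_{Q\in\D_j}\Big(\sup_Q|g|\Big)\chi_Q .
\]

Let $\M$ be the Hardy--Littlewood maximal operator for $dw$ and the $d$-balls, and let $\M_tg=\M(|g|^t)^{1/t}$. It is dominated by a sum of $|G|$ reflected copies of the maximal operator on $(\RN,\|\cdot\|,dw)$. Hence $\M_t$ is bounded on $L^p(dw)$ for $t<p$, and on $L^p(dw;\ell^q)$ for $t<p\wedge q$; see \cite{GLY}.

\subsection{Some kernel estimates}
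For a Schwartz function $\mu$, the kernel of $T_\mu$ is
\[
T_\mu(x,y)=c_k^{-2}\int\mu(\xi)E(ix,\xi)E(-iy,\xi)\,dw(\xi)=c_k^{-1}\tau_x(\F^{-1}\mu)(-y).
\]
We say that $\mu$ has \emph{type $\Lambda$} if it is a Schwartz function whose classical Fourier transform is supported in $B(0,\Lambda)$. We use the following known facts.

\begin{enumerate}[(K1)]
\item There is a probability measure $\rho_x$ on $B(0,\|x\|)$ such that $E(ix,\xi)=\int e^{i\ip\eta\xi}d\rho_x(\eta)$; see \cite{R1}. In particular $|E(ix,\xi)|\le1$.
\item For a Schwartz function $\mu$ and all $M,t>0$,
\[
|T_{\mu(t\cdot)}(x,y)|\le C_{\mu,M}\,w(B(x,t))^{-1}(1+d(x,y)/t)^{-M}.
\]
See \cite{DH2} for $t=1$; the general case follows by scaling.
\item If $\mu$ has type $\Lambda$, then $T_\mu(x,y)=0$ for $d(x,y)>\Lambda$. Indeed, $\F^{-1}\mu$ is supported in $B(0,\Lambda)$ by the Paley--Wiener theorem \cite{J2}. By \cite[Theorem 1.7]{DH1}, $\tau_xf(-y)=0$ for $d(x,y)>\Lambda$ whenever $f$ is supported in that ball.
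\item $\|e^{-itL}f\|_\vc\lesi|t|^{-\N/2}\|f\|_1$. This follows from (K1) by analytic continuation of the heat kernel $c_k^{-1}(2t)^{-\N/2}e^{-(\|x\|^2+\|y\|^2)/4t}E(x/2t,y)$.
\end{enumerate}

We fix a radial function $\Phi$ of type $1$ which has no zero in $B(0,4)$ and satisfies $\Phi(\xi)=1+O(\|\xi\|^{\N})$ at the origin. For example, take $\Phi=1-(1-\Psi(\epsilon\cdot))^M$, where $\Psi$ is radial of type $1$, $\Psi(0)=1$, $M$ is a large integer and $\epsilon$ is small.

The next lemma is Peetre's classical argument.

\begin{lem}\label{lem-Peetre}
If $g\in L^2(dw)$ and $\F g$ is supported in $B(0,2^{j+1})$, then $[g]_j\lesi\M_tg$ for each $t\in(0,1]$.
\end{lem}
\begin{proof}
The function $g$ is bounded, so $g^*(x)=\sup_y|g(y)|(1+2^jd(x,y))^{-M}$ is finite. We have $g=T_{\mu(2^{-j}\cdot)}g$ for a fixed $\mu\in C_c^\vc$. Hence (K2) and the doubling property give
\begin{align*}
g^*(x)&\lesi\int\f{|g(z)|\,dw(z)}{w(B(z,2^{-j}))(1+2^jd(x,z))^{M}}\\
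&\le g^*(x)^{1-t}\int\f{|g(z)|^t\,dw(z)}{w(B(z,2^{-j}))(1+2^jd(x,z))^{Mt}} .
\end{align*}
For $M$ large, the last integral is $\lesi\M(|g|^t)(x)$. Since $[g]_j\lesi g^*$, the lemma follows.
\end{proof}

We turn to the Dunkl kernel. A \emph{parabolic subsystem} is the set of roots in the span of some of the simple roots. It is \emph{proper} if it differs from $R$. For parabolic $\Sigma,\Sigma'$ define
\[
\kappa(\Sigma,\Sigma')=\min_{\sigma\in G}k\big(R\setminus(\Sigma\cup\sigma\Sigma')\big).
\]
Clearly
\begin{equation}\label{eq-kappa}
\kappa(\Sigma,\Sigma')\ge k(R\setminus\Sigma)-k(\Sigma').
\end{equation}
Let $R_x(t)$ be the parabolic subsystem generated by the simple roots $\nu_i$ with $x_i<t$. For $\nu\in R$, let $\nu^*(x)$ be the largest $x_i$ such that $\nu_i$ occurs in the expansion of $\nu$. Then
\begin{equation}\label{eq-nustar}
\nu\in R_x(t)\iff\nu^*(x)<t,\qquad\qquad \nu^*(x)\simeq|\ip\nu{x^+}|.
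\end{equation}
Finally, put $S(x,\xi)=\sum_{\sigma\in G}|E(ix,\sigma\xi)|^2$.

\begin{thm}\label{thm-kernel}
For all $x,\xi\in\RN$,
\[
S(x,\xi)\lesi\exp\Big(-\int_0^\vc\kappa\big(R_x(t),R_\xi(1/t)\big)\f{dt}t\Big).
\]
\end{thm}

The proof uses the monotonicity of $S$, which goes back to \cite{J1}. It also uses a Levinson-type correction along rays of increasing singularity, as in \cite{RJ,La,CLWW}. The gain comes from discarding the resonant terms, which have a favourable sign, instead of estimating them.

\begin{proof}
Both sides are $G$-invariant in each variable. By continuity and Fatou's lemma we may assume that $x,\xi\in\C$. Let $x(t)\in\C$ have coordinates $t\wedge x_i$ for $i\le n$ and $x_i$ for $i>n$. Put
\[
F_\sigma(t)=E(ix(t),\sigma\xi),\qquad S(t)=\sum_\sigma|F_\sigma(t)|^2.
\]
Then $S(t)\le|G|$, and $S(t)=S(x,\xi)$ for large $t$.

The numbers $x_i$ and $1/\xi_i$, $i\le n$, cut $(0,\vc)$ into at most $2n+1$ intervals $(a,b)$. On each of them $\Sigma=R_x(t)$, $\Sigma'=R_\xi(1/t)$ and $\eta=x'(t)$ are constant. Write $\kappa=\kappa(\Sigma,\Sigma')$. On the first interval $\Sigma'=R$, and on the last one $\Sigma=R$, so $\kappa=0$ on both. It therefore suffices to prove, for $0<a<b<\vc$, that
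\begin{equation}\label{eq-step}
S(b)\lesi(a/b)^\kappa S(a).
\end{equation}

For $\nu\in R_+$ let $c_\nu(t)=k(\nu)\ip\nu\eta/\ip\nu{x(t)}$. If $\nu\in\Sigma$, then $c_\nu=0$. Otherwise $\ip\nu\eta\simeq1$ and $c_\nu=k(\nu)/(t+a_\nu)$ with $0\le a_\nu\lesi a$. The equation defining $E$ reads
\begin{equation}\label{eq-ode}
F_\sigma'=i\ip\eta{\sigma\xi}F_\sigma-\sum_{\nu\in R_+}c_\nu(F_\sigma-F_{\sigma_\nu\sigma}).
\end{equation}
Consequently,
\[
S'=-\sum_{\sigma\in G}\sum_{\nu\in R_+}c_\nu|F_\sigma-F_{\sigma_\nu\sigma}|^2\le0 .
\]
We keep only the terms in $\mathcal E=\{(\nu,\sigma):\nu\in R_+\setminus(\Sigma\cup\sigma\Sigma')\}$. This set is invariant under $(\nu,\sigma)\mapsto(\nu,\sigma_\nu\sigma)$. For each $\sigma$, the sum of $2k(\nu)$ over $(\nu,\sigma)\in\mathcal E$ is at least $\kappa$. Expanding the squares, we get
\[
S'\le-\f\kappa tS+\f{Ca}{t^2}S+2\Re\sum_{\mathcal E}c_\nu F_\sigma\overline{F_{\sigma_\nu\sigma}} .
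\]

For $(\nu,\sigma)\in\mathcal E$ let $\lambda_{\nu,\sigma}=\ip\nu\eta\ip\nu{\sigma\xi}$. Since $\sigma^{-1}\nu\notin R_\xi(1/t)$ for all $t\in(a,b)$, \eqref{eq-nustar} gives $|\lambda_{\nu,\sigma}|\gtrsim1/a$. By \eqref{eq-ode},
\[
(F_\sigma\overline{F_{\sigma_\nu\sigma}})'=i\lambda_{\nu,\sigma}F_\sigma\overline{F_{\sigma_\nu\sigma}}+O(S/t).
\]
Hence the function
\[
H=2\Re\sum_{\mathcal E}\f{c_\nu}{i\lambda_{\nu,\sigma}}F_\sigma\overline{F_{\sigma_\nu\sigma}}
\]
satisfies $|H|\lesi aS/t$ and $(S-H)'\le(-\kappa/t+Ca/t^2)S$. If $C_0$ is large and $t\ge C_0a$, then $|H|\le S/2$ and
\[
(S-H)'\le\Big(-\f\kappa t+\f{C'a}{t^2}\Big)(S-H).
\]
We integrate this over $(C_0a,b)$, and use $S'\le0$ for $t\le C_0a$. This gives \eqref{eq-step} and completes the proof.
\end{proof}

Part (a) of the following corollary recovers the estimate of \cite{CLWW} mentioned in the introduction.

\begin{cor}\label{cor-kernel}
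\begin{enumerate}[\rm(a)]
\item $w(x)w(\xi)S(x,\xi)\lesi1$.
\item Let $R$ be irreducible and span $\RN$. Let $\kappa_0$ be the minimum of $\kappa(\Sigma,\Sigma')$ over proper $\Sigma,\Sigma'$. Then $\kappa_0>0$ and
\[
S(x,\xi)\lesi(1+\|x\|\|\xi\|)^{-\kappa_0}.
\]
\end{enumerate}
\end{cor}
\begin{proof}
(a) We may assume that $w(x)w(\xi)\ne0$. By \eqref{eq-kappa} and \eqref{eq-nustar}, for large $T$ the integral in Theorem \ref{thm-kernel} is at least
\[
\sum_{\nu\in R}k(\nu)\int_{1/T}^T\big(\chi_{\{t\le\nu^*(x)\}}-\chi_{\{t<1/\nu^*(\xi)\}}\big)\f{dt}t
=\sum_{\nu\in R}k(\nu)\log\big(\nu^*(x)\nu^*(\xi)\big).
\]
The right-hand side is $\log(w(x)w(\xi))+O(1)$.

(b) A proper $\Sigma$ lies in a hyperplane $u^\perp$. The span of $R\setminus u^\perp$ is invariant under the reflections in these roots. It is also invariant under the reflections in the roots of $u^\perp$, because they permute $R\setminus u^\perp$. By irreducibility this span is $\RN$. So $R\setminus u^\perp$ is not contained in $\sigma\Sigma'$ for a proper $\Sigma'$, and $\kappa_0>0$. The estimate follows because $R_x(t)$ and $R_\xi(1/t)$ are both proper for $1/\max_i\xi_i\le t\le\max_ix_i$.
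\end{proof}

\section{Multiplier theorem for the Dunkl transform}

In this section we prove Theorem \ref{mainthm}, and $2\le r\le\vc$ is fixed. We first estimate a single frequency scale, then combine the scales, and finally show that the conditions cannot be relaxed.

\subsection{A single frequency scale}

\begin{lem}\label{lem-single}
Let $0<p<\vc$, $\epsilon>0$, $j,\ell\in\Z$ and $\ell\ge0$. Let $\mu$ have type $2^\ell$, and let $A=T_{(\mu\Phi)(2^{-j}\cdot)}$. If $g$ is bounded and vanishes off $P\in\D_{j-\ell}$, then $Ag$ vanishes off $P^*$ and
\[
\|[Ag]_j\|_p\lesi2^{\ell(\alpha(p,r)+\epsilon)}\|\mu\|_{L^r(d\xi)}\|[g]_j\|_p .
\]
If $P$ is remote, then $\alpha(p,r)+\epsilon$ can be replaced by $N\max\{1/r,\theta(p)\}$.
\end{lem}

\begin{proof}
By scaling we may take $j=0$. Write $\Lambda=2^\ell$ and $\theta=\theta(p)$, and normalize $\|\mu\|_{L^r(d\xi)}=1$. The statement on supports follows from (K3).

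The operator $U=w^{1/2}\F w^{-1/2}$ is unitary on $L^2(dx)$. By Corollary \ref{cor-kernel}(a), $U$ and $U^{-1}$ have bounded kernels. Let $1/u=1/2+1/r$. By interpolation, $U$ and $U^{-1}$ map $L^u(dx)$ to $L^{u'}(dx)$. By H\"older's inequality, $w^{1/2}T_\mu w^{-1/2}=U^{-1}\mu U$ therefore maps $L^{u_1}(dx)$ to $L^{u_2}(dx)$ with norm $\lesi1$ for
\[
(u_1,u_2)=(u,2)\quad\text{and}\quad(u_1,u_2)=(2,u').
\]

For $Q\in\D_0$ with $Q\subset P^*$, put $w_Q=w(Q)$, $a_Q=\sup_Q|g|$ and $b_Q=\sup_Q|Ag|$. We apply (K2) and (K3) to $T_\Phi$, and use $w\lesi w_Q$ on $Q^*$. This gives
\[
b_Q\lesi w_Q^{-1}\int_{Q^*}|T_\mu g|\,dw\lesi w_Q^{-1/2}\|w^{1/2}T_\mu g\|_{L^{u_2}(Q^*,dx)} .
\]
Also $\|w^{1/2}g\|_{L^{u_1}(Q,dx)}\lesi w_Q^{1/2}a_Q$. Hence, for both pairs of exponents,
\begin{equation}\label{eq-discrete}
\|w_Q^{1/2}b_Q\|_{\ell^{u_2}}\lesi\|w_Q^{1/2}a_Q\|_{\ell^{u_1}} .
\end{equation}
Let $1/v=\max\{1/r-\theta,0\}$, $X=w(P^*)^\theta$ and $Y=\|w_Q^{-\theta}\|_{\ell^v}$. If $p\le2$, H\"older's inequality gives
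\[
\|w_Q^{1/p}b_Q\|_{\ell^p}\le X\|w_Q^{1/2}b_Q\|_{\ell^2},\qquad
\|w_Q^{1/2}a_Q\|_{\ell^u}\le Y\|w_Q^{1/p}a_Q\|_{\ell^p}.
\]
If $p\ge2$, it gives
\[
\|w_Q^{1/p}b_Q\|_{\ell^p}\le Y\|w_Q^{1/2}b_Q\|_{\ell^{u'}},\qquad
\|w_Q^{1/2}a_Q\|_{\ell^2}\le X\|w_Q^{1/p}a_Q\|_{\ell^p}.
\]
In either case \eqref{eq-discrete} yields $\|[Ag]_0\|_p\lesi XY\|[g]_0\|_p$. It remains to estimate $XY$.

If $P$ is remote, the numbers $w_Q$ are all comparable. Then
\[
XY\lesi\Lambda^{N(\theta+1/v)}=\Lambda^{N\max\{1/r,\theta\}}.
\]
In general, put $h(t)=1+\Lambda/(1+|t|)$. By \eqref{eq-volume},
\[
w(P^*)/w_Q\simeq\Lambda^N\prod_{\nu\in R}h(\ip\nu x)^{k(\nu)},\qquad x\in Q.
\]
If $v=\vc$, we obtain $XY\lesi\Lambda^{\N\theta}$, and $\N\theta=\alpha(p,r)$ in this case. If $v<\vc$, then
\begin{equation}\label{eq-XY}
XY\lesi\Lambda^{N\theta}\Big(\int_{P^*}\prod_{\nu\in R}h(\ip\nu x)^{k(\nu)\theta v}dx\Big)^{1/v}.
\end{equation}
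The set $P^*$ is covered by $|G|$ products of balls $B_i\subset V_i$ of radius $O(\Lambda)$, and over each product the integral factors. The factor with $i=0$ is $O(\Lambda^{N_0})$.

For $i\ge1$ and $\nu\in R_i$, let $c_\nu=N_ik(\nu)/k(R_i)$ and $e_\nu=\nu/\sqrt2$. A $G$-invariant quadratic form on $V_i$ is a multiple of $\|x\|^2$. Comparing traces, we find that $\sum_{\nu\in R_i}c_\nu e_\nu\otimes e_\nu$ is the identity of $V_i$. Under this condition, Ball's form of the Brascamp--Lieb inequality \cite{Ba} states that
\[
\int_{V_i}\prod_\nu h_\nu(\ip{e_\nu}x)^{c_\nu}dx\le\prod_\nu\Big(\int_{\mathbb R}h_\nu\Big)^{c_\nu}\qquad\text{for all }h_\nu\ge0.
\]
Let $\beta_i=\theta vk(R_i)/N_i$, so that $k(\nu)\theta v=\beta_ic_\nu$. The integral of $h^{\beta_i}$ over an interval of length $O(\Lambda)$ is $\lesi\Lambda^{\max\{1,\beta_i\}}\log(2\Lambda)$. Since $\sum c_\nu=N_i$, it follows that
\[
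\int_{B_i}\prod_{\nu\in R_i}h(\ip\nu x)^{k(\nu)\theta v}dx\lesi\Lambda^{\max\{N_i,\,\theta vk(R_i)\}}\log^{N_i}(2\Lambda).
\]
We insert this in \eqref{eq-XY} and note that
\[
N_i\theta+\max\{N_i/v,\theta k(R_i)\}=\max\{N_i/r,\N_i\theta\}.
\]
Thus $XY\lesi\Lambda^{\alpha(p,r)+\epsilon}$, which completes the proof.
\end{proof}

\subsection{A vector-valued inequality}
The next lemma combines the scales with a logarithmic loss, in the spirit of Seeger \cite{Se}. The splittings in its proof are modelled on those used for martingale inequalities \cite{Bu}. The point is that the $L^q$ bound is required only on remote cubes.

\begin{lem}\label{lem-vector}
Let $0<p,q<\vc$, let $\ell\ge0$ be an integer, and let $J\subset\Z$ be finite. For $j\in J$, let $A_j$ be a linear operator with the following properties. Whenever $g$ is bounded and vanishes off $P\in\D_{j-\ell}$, the function $A_jg$ vanishes off $P^*$, and
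\[
\|[A_jg]_j\|_p\le\|[g]_j\|_p,\qquad\qquad \|[A_jg]_j\|_q\le\|[g]_j\|_q\ \text{ if $P$ is remote}.
\]
For bounded $g$ put $A_jg=\sum_PA_j(g\chi_P)$. Then, with a constant independent of $J$ and $\ell$,
\[
\|(A_jg_j)_{j\in J}\|_{L^p(dw;\ell^q)}\lesi(\ell+1)^{1/(1\wedge p\wedge q)}\|([g_j]_j)_{j\in J}\|_{L^p(dw;\ell^q)} .
\]
\end{lem}

\begin{proof}
We split $J$ into $\ell+1$ residue classes. It is then enough to prove the estimate without the factor in $\ell$ when distinct elements of $J$ differ by more than $\ell$. By bounded overlap, for every bounded $g$,
\begin{equation}\label{eq-Lp}
\|[A_jg]_j\|_p\lesi\|[g]_j\|_p .
\end{equation}
This settles the case $p=q$.

Let $Z_j$ be the union of the sets $P^*$ over all $P\in\D_{j-\ell}$ which are not remote. Then $\delta\lesi2^{\ell-j}$ on $Z_j$. Suppose that $u_j\ge0$, $j\in J$, are functions with $u_j$ constant on the cubes of $\D_j$. Put
\[
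u=\max_{j\in J}u_j,\qquad u_j^-=\max_{i\in J,\ i<j}u_i,\qquad\Omega_j=Z_j\cup\{u_j>2u_j^-\},
\]
where an empty maximum is $0$. Note that $u_j^-$ is constant on each $P\in\D_{j-\ell}$. We claim that for every $t>0$,
\begin{equation}\label{eq-sparse}
\sum_j\int_{\Omega_j}u_j^t\,dw\lesi\int u^t\,dw .
\end{equation}
At each point, the values $u_j$ with $u_j>2u_j^-$ increase geometrically. This accounts for the sets $\{u_j>2u_j^-\}$. Next, every $Q\in\D_j$ has a child of comparable measure on which $\delta\ge2^{-j-1}$. So the integral of $u_j^t$ over $Z_j$ is controlled by its integral over $Z_j\cap\{\delta\ge2^{-j-1}\}$. These sets have bounded overlap, because the elements of $J$ are $\ell$-separated. This proves \eqref{eq-sparse}.

Write $a_j=[g_j]_j$ and $b_j=[A_jg_j]_j$, and assume that $\|(a_j)\|_{L^p(dw;\ell^q)}=1$.

\medskip
\textbf{Case 1: $q<p$.} Let $t=(p/q)'$, and let $h\ge0$ satisfy $\|h\|_t=1$. Let $u_j$ be the conditional expectation of $h$ with respect to $\D_j$ and $dw$. Then $\|u\|_t\lesi1$ by Doob's inequality. By duality it suffices to bound $\sum_j\int b_j^qh\,dw=\sum_j\int b_j^qu_j\,dw$. H\"older's inequality, \eqref{eq-Lp} and \eqref{eq-sparse} give
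\[
\sum_j\int_{\Omega_j}b_j^qu_j\,dw\lesi\Big(\sum_j\|a_j\|_p^p\Big)^{q/p}\le1 .
\]
Now let $P\in\D_{j-\ell}$ be disjoint from $Z_j$. All cubes of $\D_{j-\ell}$ in $P^*$ are remote, so $\int_Pb_j^q\,dw\lesi\int_{P^*}a_j^q\,dw$. On $P\setminus\Omega_j$ we have $u_j\le2u_j^-$, and the constant value of $u_j^-$ on $P$ is $\lesi\inf_{P^*}\M u$. Therefore
\[
\sum_j\int_{\RN\setminus\Omega_j}b_j^qu_j\,dw\lesi\int\sum_ja_j^q\,\M u\,dw\le\|\M u\|_t\lesi1 .
\]

\medskip
\textbf{Case 2: $p<q$.} Let $u_j=(\sum_{i\in J,\,i\le j}a_i^q)^{1/q}$, so that $\|u\|_p=1$. By \eqref{eq-Lp} and \eqref{eq-sparse},
\[
\|(A_j(g_j\chi_{\Omega_j}))\|_{L^p(dw;\ell^q)}^p\le\sum_j\|A_j(g_j\chi_{\Omega_j})\|_p^p\lesi\sum_j\int_{\Omega_j}u_j^p\,dw\lesi1 .
\]
It remains to treat $g_j'=g_j(1-\chi_{\Omega_j})$. Let $v=\M_{p/2}u$, so that $\|v\|_p\lesi1$. Suppose that $g_j'\chi_P\ne0$ for some $P\in\D_{j-\ell}$. Then $P$ is remote, and the value of $u_j^-$ on $P$ is positive and $\lesi\inf_{P^*}v$. Moreover $u_j\le2u_j^-$ on $P\setminus\Omega_j$. Since $p-q<0$, summing over $P$ gives
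\[
\int|A_jg_j'|^qv^{p-q}dw\lesi\int_{\{u_j>0\}}a_j^qu_j^{p-q}dw .
\]
Comparison with the integral of $\lambda^{p/q-1}$ over $(0,u^q)$ shows that $\sum_ja_j^qu_j^{p-q}\le\f qpu^p$. Hence, by H\"older's inequality,
\[
\int\Big(\sum_j|A_jg_j'|^q\Big)^{p/q}dw\le\Big(\int\sum_j|A_jg_j'|^qv^{p-q}dw\Big)^{p/q}\Big(\int v^pdw\Big)^{1-p/q}\lesi1 .
\]
This completes the proof.
\end{proof}

\subsection{Sufficiency}
\begin{proof}[Proof of Theorem \ref{mainthm}, sufficiency]
Let $\alpha_0=\max\{\alpha(p,r),N\theta(q)\}<\alpha$, and normalize $\|m\|_{r,\alpha}=1$. Note that $\alpha_0\ge N/r$.

The functions $m_j=\psi(\cdot)m(2^j\cdot)/\Phi$ have compact support and are uniformly bounded in the classical Besov space $B^\alpha_{r,\vc}(\RN)$. The classical Littlewood--Paley decomposition therefore gives $m_j=\sum_{\ell\ge0}\mu_{j,\ell}$, where $\mu_{j,\ell}$ has type $2^\ell$ and
\[
\|\mu_{j,\ell}\|_{L^r(d\xi)}\lesi2^{-\ell\alpha}.
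\]
Since $\alpha>N/r$, the series converges uniformly. Let $A_{j,\ell}$ be the multiplier operator with symbol $(\mu_{j,\ell}\Phi)(2^{-j}\cdot)$. With $f_j$ as in \eqref{eq-norms},
\[
2^{js}\varphi(2^{-j}\sqrt L)T_mf=\sum_{\ell\ge0}A_{j,\ell}f_j\qquad\text{in }L^2(dw).
\]
Fix $0<\epsilon<\alpha-\alpha_0$. We apply Lemma \ref{lem-single} with exponent $p$ on all cubes, and with exponent $q$ on remote cubes. It shows that the operators $c\,2^{\ell(\alpha-\alpha_0-\epsilon)}A_{j,\ell}$ satisfy the hypotheses of Lemma \ref{lem-vector} for some $c>0$. Moreover, Lemma \ref{lem-Peetre} and the vector-valued maximal inequality give
\[
\|([f_j]_j)\|_{L^p(dw;\ell^q)}\lesi\|f\|_{\FF}.
\]
Letting $J$ increase to $\Z$ in Lemma \ref{lem-vector}, we obtain
\[
\|(A_{j,\ell}f_j)_j\|_{L^p(dw;\ell^q)}\lesi(\ell+1)^{1/(1\wedge p\wedge q)}2^{-\ell(\alpha-\alpha_0-\epsilon)}\|f\|_{\FF}.
\]
Summing in $\ell$ proves the estimate in (a).

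For (b), Lemma \ref{lem-single}, bounded overlap and Lemma \ref{lem-Peetre} give
\[
\|A_{j,\ell}f_j\|_p\lesi2^{-\ell(\alpha-\alpha(p,r)-\epsilon)}\|f_j\|_p .
\]
We sum in $\ell$ and then take the $\ell^q$ norm in $j$.
\end{proof}

\subsection{Necessity}
Let $\A=\{3/4<\|\xi\|<5/4\}$. We use the standard fact that multiplications by test functions, and dilations by factors comparable to $1$, are uniformly bounded on $W^r_\alpha$.

\begin{prop}\label{prop-nec}
Let $0<p<\vc$ and $\alpha>0$. Suppose that
\begin{equation}\label{eq-onescale}
\|T_mf\|_p\lesi\|m\|_{W^r_\alpha}\|f\|_p\qquad\text{whenever }m,\F f\in C_c^\vc(\A).
\end{equation}
Then $\alpha>\alpha(p,r)$.
\end{prop}

\begin{proof}
Suppose not. Increasing $\alpha$, we may assume that $\alpha=\alpha(p,r)$. All multipliers below are supported in a fixed compact subset of $\A$. For such multipliers and $p>2$, (K2) and \eqref{eq-onescale} bound the norm of $T_m$ on all of $L^p(dw)$, and hence on $L^{p'}(dw)$. So we may assume that $p\le2$. Write $\theta=\theta(p)$.

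Let $V'$ be the sum of the spaces $V_i$ with $\N_i\theta>N_i/r$, and let $V''$ be the sum of the others. The weight and the transform factor over $V'\oplus V''$, and primes will refer to this splitting. Then $\alpha=\N'\theta+N''/r$. Fix a unit vector $\xi_0$, and smooth functions $\beta',\beta''$ which equal $1$ near the origin and have small supports. For $\Lambda\ge1$ define
\[
m_\Lambda(\xi)=\Lambda^{-\N'\theta}e^{-i\Lambda\|\xi'\|^2}\beta'(\xi'-\xi_0')\,\beta''(\Lambda(\xi''-\xi_0'')).
\]
Each derivative costs a factor $\Lambda$, and the support has measure $O(\Lambda^{-N''})$. Interpolating between integer orders gives $\|m_\Lambda\|_{W^r_\alpha}\lesi1$.

\medskip
\textbf{Case 1: $V'=\{0\}$.} Then $\alpha=N/r$, so $r<\vc$. As $\Lambda\to\vc$, $m_\Lambda$ tends weakly to $0$ in $W^r_\alpha$. By Mazur's lemma, some convex combinations $m$ of the $m_\Lambda$ have arbitrarily small norm. Each of them equals $1$ near $\xi_0$, so $T_mf=f$ for some admissible $f\ne0$. This contradicts \eqref{eq-onescale}.

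\medskip
\textbf{Case 2: $V'\ne\{0\}$.} Then $p<2$. Fix a Schwartz function $f'$ on $V'$ with $\|f'\|_2=1$, whose transform is supported where $\beta'(\cdot-\xi_0')=1$. Put
\[
F_\Lambda=\Lambda^{-\N'\theta}e^{-i\Lambda L'}f',\qquad h_\Lambda=|e^{-i\Lambda L'}f'|^2 .
\]
Then $\int h_\Lambda dw'=1$, and $h_\Lambda\lesi\Lambda^{-\N'}$ by (K4). It follows that
\[
|F_\Lambda|^p=\Lambda^{-\N'(1-p/2)}h_\Lambda^{p/2}\gtrsim h_\Lambda .
\]
Since $h_\Lambda\to0$ uniformly, we can choose inductively $\Lambda_1<\Lambda_2<\cdots$ and disjoint bounded sets $E_l\subset V'$ with $\int_{E_l}h_{\Lambda_l}dw'\ge1/2$.

Given $J$, take a Schwartz function $f''$ on $V''$ with $\|f''\|_p=1$, whose transform is supported where $\beta''(\Lambda_l(\cdot-\xi_0''))=1$ for all $l\le J$. Let $f=f'\otimes f''$. Then $T_{m_{\Lambda_l}}f=F_{\Lambda_l}\otimes f''$, and so
\begin{equation}\label{eq-lower}
\Big\|\Big(\sum_{l\le J}|T_{m_{\Lambda_l}}f|^2\Big)^{1/2}\Big\|_p\gtrsim J^{1/p}.
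\end{equation}

If $p<1$, we apply \eqref{eq-onescale} to $\sum\pm m_{\Lambda_l}$ and use Khintchine's inequality. The left-hand side of \eqref{eq-lower} is then $O(J)$, which is a contradiction.

Now let $1\le p<2$. Fix $\chi\in C_c^\vc(\A)$ equal to $1$ on the supports of all the $m_\Lambda$. By \eqref{eq-onescale}, the map
\[
\mathcal Bg=T_{\chi(I-\Delta)^{-\alpha/2}g}f
\]
extends to a bounded operator from $L^r(d\xi)$, or from $C_0(\RN)$ if $r=\vc$, to $L^p(dw)$. Its norm is bounded independently of $J$. By Krivine's form of Grothendieck's inequality \cite[Theorem 1.f.14]{LT}, every bounded operator between Banach lattices satisfies
\[
\Big\|\Big(\sum|\mathcal Bg_l|^2\Big)^{1/2}\Big\|\lesi\|\mathcal B\|\,\Big\|\Big(\sum|g_l|^2\Big)^{1/2}\Big\|.
\]
Take $g_l=(I-\Delta)^{\alpha/2}m_{\Lambda_l}$. Since $r\ge2$, the right-hand side is $O(J^{1/2})$. This again contradicts \eqref{eq-lower}.
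\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}, necessity]
If $\F f$ is supported in $\A$, then both norms in \eqref{eq-norms} equal $\|f\|_p$. So either estimate of the theorem implies \eqref{eq-onescale}, and hence $\alpha>\alpha(p,r)$.

It remains to show that the estimate in (a) forces $\alpha>N\theta(q)$. Let $T^0_\mu$ denote the classical Fourier multiplier with symbol $\mu$. We shall prove that
\begin{equation}\label{eq-transfer}
\|T^0_\mu h\|_{L^q(dx)}\lesi\|\mu\|_{W^r_\alpha}\|h\|_{L^q(dx)}\qquad\text{whenever }\mu,\widehat h\in C_c^\vc(\A).
\end{equation}
Proposition \ref{prop-nec}, applied with $k=0$ and exponent $q$, then gives $\alpha>N\theta(q)$.

Fix a nonzero $\phi\in C_c^\vc(\C)$. For $\xi_0\in\RN$ and $j\ge1$, let $u_j(x)=\phi(x)e^{i2^j\ip{\xi_0}x}$. The support of $\phi$ avoids the reflecting hyperplanes. So $D_\eta u_j-i2^j\ip\eta{\xi_0}u_j$ is bounded in $L^2(dw)$, uniformly in $j$. By Plancherel's theorem, the $L^2(dw)$ norm of $\|2^{-j}\xi-\xi_0\|\,\F u_j(\xi)$ is $O(2^{-j})$. Hence, for $\mu\in C_c^\vc$,
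\[
\|T_{\mu(2^{-j}\cdot)}u_j-\mu(\xi_0)u_j\|_2=O(2^{-j}).
\]
By (K2), the same difference is $O((1+\|x\|)^{-M})$ for every $M$, uniformly in $j$. By H\"older's inequality its $L^p(dw)$ norm is thus $O(2^{-cj})$ for some $c>0$. It follows that for every trigonometric polynomial $g$,
\begin{equation}\label{eq-wave}
\big\|T_{\mu(2^{-j}\cdot)}[\phi\,g(2^j\cdot)]-\phi\,(T^0_\mu g)(2^j\cdot)\big\|_p=O(2^{-cj}).
\end{equation}

Let $\mu,h$ be as in \eqref{eq-transfer}, and let $g=\sum_{a\in\Z^N}h(\cdot+Ta)$ with $T>0$. This is a trigonometric polynomial with frequencies in $\A$. Choose $\chi\in C_c^\vc(\A)$ equal to $1$ at these frequencies, and put
\[
m=\sum_{j=1}^J\mu(2^{-j}\cdot),\qquad f=\sum_{j=1}^J2^{-js}T_{\chi(2^{-j}\cdot)}[\phi\,g(2^j\cdot)] .
\]
Then $\|m\|_{r,\alpha}\lesi\|\mu\|_{W^r_\alpha}$. The $j$-th term of $f$ is precisely $\varphi(2^{-j}\sqrt L)f$. We apply the estimate in (a), and use \eqref{eq-wave} for the symbols $\chi$ and $\mu\chi$. The errors are summable in $j$, so
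\[
\Big\|\phi\Big(\sum_{j=1}^J|(T^0_\mu g)(2^j\cdot)|^q\Big)^{1/q}\Big\|_p\lesi\|\mu\|_{W^r_\alpha}\Big\|\phi\Big(\sum_{j=1}^J|g(2^j\cdot)|^q\Big)^{1/q}\Big\|_p+O(1).
\]
Here only the term $O(1)$ depends on $\mu$ and $g$, and it does not depend on $J$.

Divide by $J^{1/q}$ and let $J\to\vc$. The map $x\mapsto2x$ is ergodic on $\mathbb T=\RN/T\Z^N$. So Birkhoff's theorem and dominated convergence give
\[
\|T^0_\mu g\|_{L^q(\mathbb T)}\lesi\|\mu\|_{W^r_\alpha}\|g\|_{L^q(\mathbb T)}.
\]
The function $T^0_\mu g$ is the periodization of the Schwartz function $T_\mu^0h$. Letting $T\to\vc$ yields \eqref{eq-transfer}, and the proof of Theorem \ref{mainthm} is complete.
\end{proof}

\section{Boundedness of the Dunkl translations}

The operator $\tau_x$ is the tensor product of the Dunkl translations on the spaces $V_i$, and on $V_0$ it is an ordinary translation. By Fubini's theorem it suffices to prove Theorem \ref{thm-translation} when $R$ is irreducible and spans $\RN$. We assume this from now on.

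For parabolic subsystems $\Sigma_1,\Sigma_2,\Sigma_3$ put
\[
e(\Sigma_1,\Sigma_2,\Sigma_3)=\kappa(\Sigma_1,\Sigma_3)+\kappa(\Sigma_2,\Sigma_3)-k(R\setminus\Sigma_3).
\]
Let $e_0$ be the minimum of $e$ over proper $\Sigma_1,\Sigma_2,\Sigma_3$, and let $e_-=\max\{0,-e_0\}$. We shall prove (b) with
\begin{equation}\label{eq-theta0}
\theta_0=\f{\kappa_0}{2(\kappa_0+e_-)},
\end{equation}
and we shall prove \eqref{eq-L1} whenever $e_0>0$.

\subsection{Triple products of Dunkl kernels}
We first record an integration by parts.

\begin{lem}\label{lem-parts}
Let $F=(F_a)$ be a finite family of smooth functions on $(1/4,4)^N$ such that
\[
\partial_lF_a=iY_{a,l}F_a+\sum_{a'}B_{a,a',l}F_{a'},\qquad 1\le l\le N,
\]
where the $Y_{a,l}$ are real constants and the $B_{a,a',l}$ are smooth. Let $Y=\min_a\max_l|Y_{a,l}|$. Then for $u\in C_c^\vc((1/4,4)^N)$, every $a$ and every integer $M\ge0$,
\[
\Big|\int F_au\,d\zeta\Big|\le C(1+Y)^{-M}\|u\|_{C^M}\sup_{\operatorname{supp}u}\|F\| .
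\]
The constant depends only on $M$, $N$, the size of the family and the $C^M$ norms of the $B_{a,a',l}$.
\end{lem}
\begin{proof}
We may assume that $Y\ge1$. Choose $l$ with $|Y_{a,l}|\ge Y$. Then
\[
iY_{a,l}\int F_au=-\int F_a\partial_lu-\sum_{a'}\int F_{a'}B_{a,a',l}u,
\]
and the lemma follows by induction on $M$.
\end{proof}

For $j\in\Z^N$, let
\[
W_j=\{\xi\in\C:2^{j_l-1}\le\xi_l\le2^{j_l+1},\ 1\le l\le N\},\qquad\pi_j=\prod_l(1\wedge2^{j_l}).
\]
The functions $\varphi^j(\xi)=\prod_l\varphi(2^{-j_l}\xi_l)$ form a partition of unity on $\C$ subordinate to the boxes $W_j$. Both $w(\xi)$ and $\|\xi\|$ are essentially constant on each box. Moreover,
\begin{equation}\label{eq-sum}
\sum_{j\in\Z^N}\pi_j\sup_{\xi\in W_j}(1+\|\xi\|)^{-\epsilon}<\vc\qquad\text{for every }\epsilon>0 .
\end{equation}
Define
\[
K_\Lambda(x,y,z)=\int E(ix,\xi)E(iy,\xi)E(iz,\xi)\Phi(\xi/\Lambda)\,dw(\xi).
\]

\begin{prop}\label{prop-triple}
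Let $\|x\|\le1\le\Lambda$, $y\in\RN$ and $M>0$. Then
\[
\|K_\Lambda(x,y,\cdot)\|_1\lesi\sum_{j\in\Z^N}\pi_j\sup_{\xi\in W_j}(1+\|\xi\|/\Lambda)^{-M}\,\Theta(\xi)^{1/2},
\]
where
\[
\Theta(\xi)=\exp\Big(-\int_0^1e\big(R_x(t),R_y(t),R_\xi(1/t)\big)\f{dt}t\Big).
\]
\end{prop}

\begin{proof}
By (K1), the function $E(ix,\cdot)\Phi(\cdot/\Lambda)$ has type $2$. So by (K3), $K_\Lambda(x,y,\cdot)$ vanishes off the set $O=\{z:d(z,-y)\le2\}$, which is a union of at most $|G|$ balls of radius $2$. It is important that we restrict to $O$ before decomposing in $\xi$. On $O$ we have
\[
w(z)\lesi w_1(y):=\prod_{\nu\in R}(1+|\ip\nu y|)^{k(\nu)}.
\]

For $a=(\sigma_1,\sigma_2,\sigma_3)\in G^3$ put
\[
F_a(\xi)=E(i\sigma_1x,\xi)E(i\sigma_2y,\xi)E(i\sigma_3z,\xi).
\]
Then $\|F\|^2=S(x,\xi)S(y,\xi)S(z,\xi)$. Splitting $\RN$ into chambers, we find that
\[
K_\Lambda(x,y,z)=\sum_{\sigma\in G}\sum_{j\in\Z^N}I_{\sigma,j}(z),\qquad I_{\sigma,j}(z)=\int_\C F_{(\sigma,\sigma,\sigma)}(\xi)\varphi^j(\xi)\Phi(\xi/\Lambda)\,dw(\xi).
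\]
Let $(\omega_l)$ be the basis dual to the simple roots. On $W_j$ we use the coordinates $\zeta_l=2^{-j_l}\xi_l$. The equation defining $E$ gives
\begin{multline*}
\partial_{\zeta_l}E(i\sigma x,\xi)=i2^{j_l}\ip{\sigma x}{\omega_l}E(i\sigma x,\xi)\\
-\sum_{\nu\in R_+}k(\nu)\f{2^{j_l}\ip\nu{\omega_l}}{\ip\nu\xi}\big(E(i\sigma x,\xi)-E(i\sigma_\nu\sigma x,\xi)\big).
\end{multline*}
Here $\ip\nu\xi=\sum_l2^{j_l}\ip\nu{\omega_l}\zeta_l$ is a sum of nonnegative terms. Hence the quotients above, and all their $\zeta$-derivatives, are bounded on $(1/4,4)^N$ uniformly in $j$. Lemma \ref{lem-parts} therefore applies to $(F_a)$, with
\[
Y_{a,l}=2^{j_l}\ip{\sigma_1x+\sigma_2y+\sigma_3z}{\omega_l}.
\]
For the same reason, $\varphi^j\Phi(\cdot/\Lambda)w$ has $C^{2N}$ norm in $\zeta$ at most $Cw(\xi)(1+\|\xi\|/\Lambda)^{-M}$, for any $\xi\in W_j$.

By Corollary \ref{cor-kernel}(a), $w(\xi)w(z)S(z,\xi)\lesi1$. So for $z\in O$ we obtain
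\begin{multline*}
|I_{\sigma,j}(z)|w(z)\lesi\sum_{a\in G^3}\prod_l\f{2^{j_l}}{(1+|Y_{a,l}|)^2}\\
\times\sup_{\xi\in W_j}(1+\|\xi\|/\Lambda)^{-M}\big[w(\xi)w_1(y)S(x,\xi)S(y,\xi)\big]^{1/2}.
\end{multline*}
On each ball of $O$, the coordinates $\ip{\sigma_3z}{\omega_l}$ range over intervals of bounded length. Thus the Lebesgue integral over $O$ of the product in $l$ is $\lesi\pi_j$.

It remains to show that $w(\xi)w_1(y)S(x,\xi)S(y,\xi)\lesi\Theta(\xi)$. Write $\Sigma_1=R_x(t)$, $\Sigma_2=R_y(t)$ and $\Sigma_3=R_\xi(1/t)$. By \eqref{eq-nustar}, up to bounded errors,
\[
\log w_1(y)=\int_1^\vc k(R\setminus\Sigma_2)\f{dt}t,\qquad
\log w(\xi)=\int_0^1k(R\setminus\Sigma_3)\f{dt}t-\int_1^\vc k(\Sigma_3)\f{dt}t .
\]
By Theorem \ref{thm-kernel}, again up to bounded errors,
\[
\log S(x,\xi)\le-\int_0^1\kappa(\Sigma_1,\Sigma_3)\f{dt}t,\qquad\log S(y,\xi)\le-\int_0^\vc\kappa(\Sigma_2,\Sigma_3)\f{dt}t .
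\]
We add these four relations. The integrals over $(1,\vc)$ have a nonpositive sum by \eqref{eq-kappa}, and those over $(0,1)$ add up to $\log\Theta(\xi)$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-translation}}
Since $\tau_0=I$, by scaling it suffices to consider $\|x\|=1$. Let $\tau_{x,\Lambda}=\tau_xT_{\Phi(\cdot/\Lambda)}$. We claim that for $\Lambda\ge1$ and $\epsilon>0$,
\begin{equation}\label{eq-three}
\|\tau_{x,\Lambda}\|_{L^1(dw)\to L^1(dw)}\lesi
\begin{cases}
\delta(x)^{-k(R)}&\text{if }\delta(x)>0,\\
1&\text{if }e_0>0,\\
\Lambda^{e_-/2+\epsilon}&\text{in all cases}.
\end{cases}
\end{equation}
The kernel of $\tau_{x,\Lambda}$ at $(z,y)$ is $c_k^{-2}K_\Lambda(x,-y,z)$. So we must bound $\|K_\Lambda(x,y,\cdot)\|_1$ uniformly in $y$.

This norm is symmetric in $x$ and $y$, and it is invariant under $(x,y,\Lambda)\mapsto(x/t,y/t,t\Lambda)$. We rescale with $t=\max\{1\wedge\|y\|,1/\Lambda\}$, which does not increase $\Lambda$, and we exchange $x$ and $y$ if necessary. This leads to one of the two cases below. In both we use that $e\ge-k(R)$, and that $e=0$ when $\Sigma_3=R$. The latter happens exactly for $t<1/\max_l\xi_l$.

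\medskip
\textbf{Case 1: $\|x\|\le1$ and $\Lambda=1$.} Here $\Theta(\xi)\lesi(1+\|\xi\|)^{k(R)}$. Proposition \ref{prop-triple} with $M$ large, together with \eqref{eq-sum}, gives the bound $O(1)$.

\medskip
\textbf{Case 2: $1=\|x\|\le\|y\|$ and $\Lambda\ge1$.} There is a constant $c>0$ such that $R_x(t)$ and $R_y(t)$ are proper for $t\le c$. Hence $\Theta(\xi)\lesi(1+\|\xi\|)^{-e_0}$. Proposition \ref{prop-triple} and \eqref{eq-sum} now give the second and third bounds in \eqref{eq-three}.

For the first bound, let $\delta_0$ be the value of $\delta$ at the original unit vector. After the rescaling, one of the points $x,y$ satisfies $\delta\ge\delta_0$. So for $t\le c\wedge\delta_0$, one of $R_x(t)$, $R_y(t)$ is empty and the other is proper. Since $\kappa(\emptyset,\Sigma_3)=k(R\setminus\Sigma_3)$, we have $e\ge\kappa_0$ for these $t$ whenever $\Sigma_3$ is proper. As $\kappa_0\le k(R)$, it follows that
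\[
\Theta(\xi)\lesi\delta_0^{-2k(R)}(1+\|\xi\|)^{-\kappa_0}.
\]
Proposition \ref{prop-triple} and \eqref{eq-sum} complete the proof of \eqref{eq-three}.

\medskip
For $f\in L^2(dw)$, $\tau_{x,\Lambda}f\to\tau_xf$ in $L^2(dw)$ as $\Lambda\to\vc$. By Fatou's lemma, the first two bounds in \eqref{eq-three} hold for $\tau_x$ itself. The adjoint of $\tau_x$ is $\tau_{-x}$. So duality and interpolation prove (a), and we also obtain \eqref{eq-L1} when $e_0>0$.

For (b), Corollary \ref{cor-kernel}(b) and the choice of $\Phi$ give
\[
\|\tau_{x,2\Lambda}-\tau_{x,\Lambda}\|_{L^2(dw)\to L^2(dw)}\lesi\sup_\xi\,(1+\|\xi\|)^{-\kappa_0/2}\big(1\wedge\|\xi\|/\Lambda\big)^{\N}\lesi\Lambda^{-\kappa_0/2}.
\]
We interpolate this with the third bound in \eqref{eq-three}. For $1<p\le2$, the norm of $\tau_{x,2\Lambda}-\tau_{x,\Lambda}$ on $L^p(dw)$ is then
\[
\lesi\Lambda^{\theta(p)(e_-+\kappa_0)-\kappa_0/2+\epsilon}.
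\]
If $\theta(p)$ is less than the number $\theta_0$ in \eqref{eq-theta0} and $\epsilon$ is small, this is summable over $\Lambda=1,2,4,\dots$. The operators $\tau_{x,1}$ are uniformly bounded on $L^1(dw)$ and $L^2(dw)$. So (b) follows for $p\le2$, and by duality for $p\ge2$.

It remains to check the examples. By the definition of $\kappa$,
\[
e(\Sigma_1,\Sigma_2,\Sigma_3)=k(R)-k(\Sigma_3)-\max_\sigma k(\sigma\Sigma_1\setminus\Sigma_3)-\max_\sigma k(\sigma\Sigma_2\setminus\Sigma_3).
\]
Thus $e_0\ge k(R)-3\max k(\Sigma)$, where the maximum is over proper $\Sigma$.
\begin{itemize}
\item For $A_1$, the only proper subsystem is empty. So $e_0>0$.
\item For $I_2(h)$, a proper subsystem has at most two roots. For odd $h$ the multiplicity is a constant $k$, and $k(R)=2hk$. For even $h$ it takes values $k_1,k_2$, and $k(R)=h(k_1+k_2)$. Hence $e_0>0$ for $h\ge5$. For $A_2=I_2(3)$ we get $e_0\ge0$, and so $\theta_0=1/2$.
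\item For $H_4$, the multiplicity is constant. There are $120$ roots, and a proper subsystem has at most $30$. So $e_0>0$.
\item For $H_3$, the multiplicity is constant and there are $30$ roots. A proper subsystem has at most $10$ roots, with equality only for type $I_2(5)$. Any two subsystems of that type share a root, since any two five-fold axes of the icosahedron lie in a common mirror. So $e_0>0$ here as well.
\end{itemize}
This proves (c) and the assertion about $A_2$, and completes the proof.\qed

\medskip

The same decomposition applies to the measures $\rho_x$ in (K1).

\begin{cor}\label{cor-ac}
If $R$ is irreducible and spans $\RN$, then $\rho_x$ is absolutely continuous for every $x\ne0$. Consequently, for any root system spanning $\RN$ and any $k>0$, $\rho_x$ is absolutely continuous whenever $x$ lies on no reflecting hyperplane.
\end{cor}

\begin{proof}
We may assume that $\|x\|=1$. For $\Lambda\ge1$, the function
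\[
h_\Lambda(z)=(2\pi)^{-N}\int E(ix,\xi)e^{-i\ip z\xi}\Phi(\xi/\Lambda)\,d\xi
\]
is a mollification of $\rho_x$, and it is supported in $B(0,2)$. We split the integral into chambers and then by the functions $\varphi^j$. For each $\sigma'\in G$, we apply Lemma \ref{lem-parts} to the family $\big(E(i\sigma x,\xi)e^{-i\ip{\sigma'z}\xi}\big)_{\sigma\in G}$.

As in the proof of Proposition \ref{prop-triple}, the piece with index $j$ has norm in $L^1(B(0,2),dz)$ at most $C\pi_j\sup_{\xi\in W_j}S(x,\xi)^{1/2}$, uniformly in $\Lambda$. These bounds are summable by Corollary \ref{cor-kernel}(b) and \eqref{eq-sum}. Each piece converges uniformly as $\Lambda\to\vc$. Hence $h_\Lambda$ converges in $L^1(dz)$, and its limit is a density for $\rho_x$.

For a reducible system, $\rho_x$ is the product of the measures attached to the components.
\end{proof}

\end{document}
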